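# Diameter and shape of the random spanning tree in random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the random spanning tree in random environment on $K_n$, at inverse temperature $\beta$, has diameter of order $n^{1/3}+n/\sqrt{n+\beta}$, uniformly in $\beta\ge0$. This proves a conjecture of Makowiec, Salvi and Sun in a form that is sharp up to constants. We also show that the tree has the shape of the Brownian tree when $\beta\ll n^{4/3}$, and the scaling limit of the minimum spanning tree when $\beta\gg n^{4/3}$.

## 1. Introduction

Give the edges of $K_n$ independent uniform variables $\omega_e\in[0,1]$. Given $\omega$, choose a spanning tree $T=T_{n,\beta}$ with probability proportional to $\exp(-\beta\sum_{e\in T}\omega_e)$. Probabilities refer to the joint law of $(\omega,T)$. The model interpolates between the uniform spanning tree ($\beta=0$) and the minimum spanning tree $T_{\min}$ of $\omega$.

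**Previous results.** Makowiec, Salvi and Sun [11] proved that $\operatorname{diam}T$ has order $n^{1/2}$ for $\beta\le cn/\log n$, and order $n^{1/3}$ for $\beta\ge n^{4/3}\log n$. Kúsz [8] independently obtained essentially the same result.

Conjecture 1.3 of [11] predicts diameter $n^{(1-a)/2+o(1)}$ when $\beta=n^{1+a+o(1)}$ and $0\le a\le1/3$; see also [8, Problem 1] and [7]. Even finding one sequence $\beta_n$ with exponent strictly between $1/3$ and $1/2$ was left open [11, Question 1]. A scaling limit was obtained in [11] for constant $\beta$, and Question 5 there asks for the limits at low and high disorder.

Let $\mathcal T$ be Aldous's Brownian continuum random tree [3], and let $d_{GH}$ be the Gromov–Hausdorff distance.

**Theorem.** Put $D=n^{1/3}+n/\sqrt{n+\beta}$.

**(a)** For every $\eta>0$ there is $C_\eta$ such that, for all $n\ge2$ and $\beta\ge0$,
$$\mathbb P\big(D/C_\eta\le\operatorname{diam}T\le C_\eta D\big)\ge1-\eta .$$

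**(b)** If $\beta=o(n^{4/3})$, then $T/\operatorname{diam}T$ converges in law to $\mathcal T/\operatorname{diam}\mathcal T$ for $d_{GH}$.

**(c)** If $\beta/n^{4/3}\to\infty$, then $n^{-1/3}d_{GH}(T,T_{\min})\to0$ in probability. Hence $n^{-1/3}T$ converges in law, for $d_{GH}$, to the scaling limit of the minimum spanning tree constructed in [1].

Part (a) implies the conjecture. In (b) we normalise by the diameter and do not identify a deterministic scaling constant. We also do not identify the limit when $\beta\asymp n^{4/3}$.

**Method.** Makowiec [10] studies fixed subtrees of $T_{\min}$ by integrating out the edge weights in favour of vertex variables, namely the times $A_v$ at which vertices join the giant component. We use this idea at positive temperature and for the whole tree. Our vertex variables form a complex Gaussian free field $\phi$, whose normalising constant cancels the partition function of the tree. Informally, $1+(n/\beta)\log|\phi_v-\zeta|^2$ plays the role of $A_v$, for a suitable centre $\zeta$.

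After the edge weights are integrated out, the network contains a large complete graph with comparable conductances. This lets us write $T$ exactly as a $p$-tree whose vertices are replaced by small trees.

We also borrow the multiscale argument of Addario-Berry, Broutin and Reed [2] (adapted to this model in [8, 11]), the auxiliary root vertex of Peres and Revelle [12], and the comparison with $p$-trees of Bhamidi, Broutin, Sen and Wang [4].

**Conventions.** We write $X\lesssim Y$ for $X\le CY$, "whp" for "with probability tending to one", and $O_P$ for boundedness in probability. Paths are self-avoiding. We use the Harris and BK inequalities and standard facts about weighted spanning trees and electrical networks, including Wilson's algorithm [9].

## 2. The random graph process

Call $x_e=n\omega_e$ the *label* of $e$, and put $\tau=n/\beta\in(0,\infty]$. Let $G_t$ be the graph of edges with $x_e\le t$. Let $\mathcal C(t)$ be its largest component, with ties broken by least vertex. Throughout, $\varepsilon=\varepsilon_n\le1/20$ and
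$$N=\varepsilon^3n\to\infty,\qquad \Lambda=N^{1/100},\qquad L=\Lambda/\varepsilon,\qquad H=G_{1-\varepsilon}.$$
The value of $\varepsilon$ will be chosen later.

Let $\theta(t)$ be the survival probability of a Poisson$(t)$ branching process. We quote two results.

* **(Q1)** [5, Theorem 4]. For fixed $A_0,\eta_0>0$ and large $n$, uniformly in $\varepsilon\le\delta\le A_0$,
$$\mathbb P\big(|\mathcal C(1+\delta)|<(\theta(1+\delta)-\eta_0\delta)n\big)\le e^{-c\delta^3n}.$$
* **(Q2)** [13]. Whp $\mathcal C(1+\varepsilon)$ has diameter $O(\varepsilon^{-1}\log N)$.

An *$r$-arm* at $v$ is a path with $r$ edges starting at $v$.

**Lemma 1.**

(i) Suppose $kp\le1-\delta$ and $0<\delta\le1/2$. In $G(k,p)$:

* a given vertex has an $r$-arm with probability at most $2e^{-\delta r/2}/(r+1)$;
* a path with $3r$ edges exists with probability at most $4kr^{-3}e^{-\delta r}$;
* a component with at least $s$ vertices exists with probability $\lesssim ks^{-3/2}e^{-\delta^2s/2}$.

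(ii) In $G_{1+\delta}$, a given vertex has an $r$-arm with probability $\lesssim\delta+1/(r+1)$.

(iii) Fix $u\ne v$ and $1\le r\le n^{1/3}$. Let $\mathcal A_r$ be the event that, in $G_{1+1/r}$, the vertices $u,v$ are joined by a path with fewer than $4r$ edges or have edge-disjoint $r$-arms. Then $\mathbb P(\mathcal A_r)\lesssim r^{-2}$. In particular, $\mathbb P(u\leftrightarrow v\text{ in }G_{1+\delta})\lesssim\delta^2$ for $\delta\ge n^{-1/3}$.

*Proof.* Let $a(r)$ be the arm probability in $G(k,p)$, and let $\mu\ge-(k-1)\log(1-p)$. Conditioning on the graph without the starting vertex and using Jensen's inequality gives $a(r)\le1-e^{-\mu a(r-1)}$. Since $1/(1-e^{-y})\ge1/y+1/2$, induction gives
$$1/a(r)\ge\tfrac12\sum_{i=0}^r\mu^{-i}.$$
For (i), take $\mu=1-\delta$ and use the AM–GM inequality. For (ii), we may assume $\delta\le1$ and take $\mu=1+2\delta$.

A path with $3r$ edges has $r+1$ vertices with two disjoint $r$-arms, so the BK and Markov inequalities give the second bound in (i). The third follows by branching process domination, since the total progeny equals $j$ with probability
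$$j^{-1}\mathbb P\big(\mathrm{Bin}(kj,(1-\delta)/k)=j-1\big)\lesssim j^{-3/2}e^{-\delta^2j/2}.$$
Finally, path counting, BK and (ii) give $\mathbb P(\mathcal A_r)\lesssim r/n+r^{-2}$. ∎

For a constant $\gamma\in(1,\sqrt2)$, set $\delta_j=\gamma^j\varepsilon$, $t_j=1+\delta_j$ and $\mathcal C_j=\mathcal C(t_j)$. Let $U_j$ be the subgraph of $G_{t_{j+2}}$ induced on the complement of $\mathcal C_j$. It is empty once $t_j\ge n$. Call a graph *small* if it has at most $\Lambda\varepsilon^{-2}$ vertices and no path longer than $L$.

**Lemma 2.** There are $\gamma$ and deterministic integers $L_j$ with $\sum_{j:t_j<n}L_j=o(L)$ such that the following hold whp.

(i) $|\mathcal C_0|\ge\varepsilon n$, and for all $j$, every path in $U_j$ has fewer than $L_j$ edges.

(ii) For $t\ge1+\varepsilon$, the components $\mathcal C(t)$ increase with $t$ and have diameter at most $L$. All other components of these $G_t$, and all components of $H$, are small.

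*Proof.* Put $\hat\delta_j=\min(\delta_j,1)$. We first show that whp, for all $j$,
$$t_{j+2}\,(1-|\mathcal C_j|/n)\le1-c\hat\delta_j. \tag{1}$$
Fix a large $A_0$. Whp $|\mathcal C(A_0)|\ge n/2$. For $A_0\le t\le n$, the probability that some set of size $s\in(n/(8t),n/2]$ has no outgoing edge in $G_t$ is at most
$$\sum_{s>n/(8t)}(8et\,e^{-t/2})^s\le2e^{-n/32}.$$
As $t_{j+2}\le2t_j$, this proves (1) for $t_j\ge A_0$. For $t_j<A_0$, use (Q1) and the duality inequality $t(1-\theta(t))\le1-c(t-1)$, taking $\eta_0$ and $\gamma-1$ small. The errors are summable, and (Q1) also gives $|\mathcal C_0|\ge\varepsilon n$.

Given the vertex set of $\mathcal C_j$, the labels inside its complement are conditioned only on producing no component of $G_{t_j}$ that beats $\mathcal C_j$. This event is increasing in the labels. By Harris's inequality, $U_j$ is therefore dominated by an Erdős–Rényi graph, to which Lemma 1(i) applies when (1) holds.

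Take $L_j=3\lceil C\hat\delta_j^{-1}\log(\hat\delta_j^3n)\rceil$ with $C$ large. The conditional probability that $U_j$ has a path with $L_j$ edges, or a component larger than $\Lambda\varepsilon^{-2}$, is
$$\lesssim(\hat\delta_j^3n)^{-1}+N\exp\big(-c\Lambda\hat\delta_j^2/\varepsilon^2\big).$$
There are $O(\log n)$ relevant indices, and $\log n=\log N+3\log(1/\varepsilon)$. Hence these bounds sum to $o(1)$, and $\sum L_j\lesssim\varepsilon^{-1}\log^2N$. This proves (i).

If $t_j\le t<t_{j+1}$, every component of $G_t$ not containing $\mathcal C_j$ lies in $U_j$ and is small. So $G_t$ has exactly one component of size at least $\varepsilon n$, which gives the nesting. Each vertex of that component is within distance $L_j$ of $\mathcal C_j$. Likewise each vertex of $\mathcal C_{i+1}$ is within distance $L_i$ of $\mathcal C_i$, so (Q2) gives the diameter bound. For $H$, apply Lemma 1(i) directly. ∎

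## 3. Inversions and the regime $\beta\gtrsim n^{4/3}$

In this section assume $\tau\le\varepsilon$. Let $j_*$ be the least $j$ with $\delta_j\ge\Lambda\varepsilon$, and put $t^*=t_{j_*+1}$ and $G^*=G_{t^*}$.

**Lemma 3.** Whp $\mathcal C_{j_*}$ lies in one component $T^*$ of $T\cap G^*$, and every vertex is within $T$-distance $L$ of $T^*$. The same holds for $T_{\min}$. Moreover,
$$\mathbb P(T\cap G^*\ne T_{\min}\cap G^*)\lesssim\tau n^2(\Lambda\varepsilon)^5. \tag{2}$$

*Proof.* Call $(f,e)$ an *inversion* if $f\notin T$ and $e\ne f$ is the edge of largest label on the cycle of $T+f$. The injection $T\mapsto T+f-e$ shows that, given the labels, this has probability at most $e^{-(x_e-x_f)/\tau}$. It also requires $e$ and $f$ to lie on a common cycle of $G_{x_e}$.

Put $\psi(t)=\big(1+n\mathbb P(1\leftrightarrow2\text{ in }G_t)\big)^2$. By BK, the expected number of inversions with $x_f\in ds$ and $x_e\in dt$, where $s<t$, is
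$$\lesssim e^{-(t-s)/\tau}\psi(t)\,ds\,dt. \tag{3}$$
Path counting gives $\psi(1-\delta)\lesssim\delta^{-2}$. With Lemma 1(iii) and monotonicity, this gives, for $\delta\ge n^{-1/3}$,
$$\psi(1+\delta)\lesssim n^2\delta^4,\qquad\int_0^{1+\delta}\psi\lesssim n^2\delta^5.$$

The expected number of inversions with $x_f\le t_j$ and $x_e>t_{j+1}$ is therefore
$$\lesssim N^2(\delta_j/\varepsilon)^4e^{-(\gamma-1)\delta_j/\varepsilon}.$$
The sum over $j\ge j_*$ is $o(1)$. So whp, for all $j\ge j_*$, vertices connected in $G_{t_j}$ are connected in $T\cap G_{t_{j+1}}$. This gives $T^*$.

For $j\ge j_*$, the $T$-path from a vertex of $\mathcal C_{j+1}$ to $\mathcal C_j$ then lies in $U_j$ until its last step, so it has length at most $L_j$. Summing over $j$ gives the distance bound. The same argument applies to $T_{\min}$, which has no inversions.

By (3), the expected number of inversions with $x_f\le t^*$ is $\lesssim\tau n^2(\Lambda\varepsilon)^5$. If there are none, every edge of $G^*\setminus T$ is the largest on a cycle, so $T_{\min}\cap G^*\subseteq T\cap G^*$. Equality follows because $T_{\min}\cap G^*$ is a maximal forest of $G^*$. ∎

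**Proof of (c).** Here $\tau n^{1/3}\to0$. Take $\varepsilon=(N/n)^{1/3}$, with $N\to\infty$ so slowly that the bound (2), which equals $\tau n^{1/3}\Lambda^5N^{5/3}$, tends to zero. Whp $T^*$ is then a common subtree of $T$ and $T_{\min}$, within distance $L=o(n^{1/3})$ of every vertex in each. ∎

**Proof of tightness in (a) when $\beta\gtrsim n^{4/3}$.** Take $\varepsilon=(N/n)^{1/3}$ with $N\to\infty$ arbitrarily slowly. It suffices to prove that whp $n^{1/3}/N\le\operatorname{diam}T\le Nn^{1/3}$.

Let $\rho=\lceil1/\varepsilon\rceil$, and let $X$ count the vertices with two disjoint $\rho$-arms in $G^*$. Whp $\operatorname{diam}T\le2L+2\rho+X$, and $\mathbb EX\lesssim n\Lambda^2\varepsilon^2=o(Nn^{1/3})$.

The expected number of pairs within $G^*$-distance $1/(\Lambda\varepsilon)$ is $\lesssim n/\varepsilon=o((\varepsilon n)^2)$. Since $T^*$ has at least $\varepsilon n$ vertices, whp its diameter exceeds $1/(\Lambda\varepsilon)\ge n^{1/3}/N$. ∎

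## 4. Replacing the edge disorder by a vertex field

From now on $\beta=o(n^{4/3})$ and $\varepsilon=\min(\tau,1/20)$, so that $N\to\infty$. There are two cases.

* In the *cold* case, $\varepsilon=\tau$, and we keep $t^*,G^*,T^*$ from Section 3.
* In the *hot* case, $\tau>\varepsilon=1/20$. Then $N\asymp n$, and we set $t^*=n$, $G^*=K_n$ and $T^*=T$.

Put $w(t)=e^{-(t-1+\varepsilon)/\tau}$ and $w_e=w(x_e)$. Given the labels, $T$ is the weighted spanning tree with conductances $w_e$. Let $Z$ be its partition function and $R(u,v)$ the effective resistance.

Given the labels, sample independently of $T$ a field $\phi\in\mathbb C^n$ with $\phi_1=0$ and density
$$\pi^{1-n}Z\exp\Big(-\sum_ew_es_e\Big),\qquad s_{uv}=|\phi_u-\phi_v|^2.$$
This is a probability density by the matrix-tree theorem. Given the labels, $s_{uv}$ is exponential with mean $R(u,v)$.

Let $\nu$ be the law of $w_e$ given $e\notin H$, and let $\kappa_0$ be its mean. Define
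$$\kappa(s;I)=\frac{\int_Iwe^{-ws}\,\nu(dw)}{\int e^{-ws}\,\nu(dw)},\qquad\kappa(s)=\kappa(s;[0,1]).$$
Let $\mathcal F_0$ be generated by $\phi$, $H$ and the labels on $H$.

**Lemma 4.** Given $\mathcal F_0$, the tree $T$ is the weighted spanning tree with conductances $w_e$ on $H$ and $\kappa(s_e)$ off $H$. Given also $T$, the variables $w_e$ for $e\in T\setminus H$ are independent, with laws $\kappa(s_e;\cdot)/\kappa(s_e)$. Whp, for all $u,v$ and $0<y\le y'$,
$$\kappa(s_{uv})\asymp\frac{\kappa_0}{1+s_{uv}},\qquad\kappa(s_{uv};[y,y'])\lesssim\kappa_0\,y'e^{-ys_{uv}}. \tag{4}$$

*Proof.* In the joint law of the labels, $\phi$ and $T$, the factor $Z$ cancels. Relative to the product law of the labels and Lebesgue measure for $\phi$, the density is
$$\pi^{1-n}\prod_ew_e^{\mathbf 1\{e\in T\}}e^{-w_es_e}.$$
This factorises over edges, which gives the first two claims.

Put $b=w(n)$. Then $\nu$ is the law of $b^U$ with $U$ uniform on $[0,1]$. Hence $w\,\nu(dw)/\kappa_0$ is the law of $V=b+(1-b)U$, and $U\le V\le b+U$.

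For $s\le b^{-1/2}$, the denominator defining $\kappa$ lies in $[1/(2e),1]$, and $\mathbb Ee^{-sV}\asymp1/(1+s)$. Also $\mathbb P(V\le y')\le y'$. So (4) holds provided all $s_{uv}\le b^{-1/2}$.

Each edge has $w_e\ge b^{1/2}$ with probability at least $1/2$. Whp every pair is therefore joined by at least $n/5$ two-step paths of such edges, giving $R(u,v)\le10b^{-1/2}/n$. The exponential tail of $s_{uv}$ and a union bound finish the proof. ∎

**Lemma 5.** For $u\ne v$ and $y\ge1$, we have $\mathbb P(s_{uv}\le y)\lesssim\varepsilon^2(1+\log y)^2$.

*Proof.* Let $r=\lfloor1/(\varepsilon(8+\log y))\rfloor$. The claim is trivial in the hot case or if $r=0$. Otherwise put $\bar t=1+1/r$, so that $w(\bar t)\le1/y$. With $\mathcal A_r$ as in Lemma 1,
$$\mathbb P(s_{uv}\le y)\le\mathbb P(\mathcal A_r)+y\,\mathbb E[R(u,v)^{-1};\mathcal A_r^c]. \tag{5}$$

For an edge with $x_e>\bar t$, let $I_e$ indicate that $e$ lies on a $u$–$v$ path in $G_{x_e}$ with fewer than $4r$ edges. Let $J_e$ be the largest $j\in\{1,\dots,r\}$ for which $G_{x_e}$ contains, edge-disjointly:

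* a path from one of $u,v$ that has $e$ among its first $2r$ edges and continues for $j-1$ edges after $e$;
* an $r$-arm at the other of $u,v$.

Put $J_e=0$ if there is no such $j$. Set $\ell_e=\max(I_e,J_e/r)$ if $x_e>\bar t$, and $\ell_e=0$ otherwise.

On $\mathcal A_r^c$, every $u$–$v$ path has $\ell$-length at least 1. If it has fewer than $4r$ edges, its edge of largest label has $I_e=1$. Otherwise, for each $\rho\in\{r+1,\dots,2r\}$, select the edge of largest label among its first $\rho$ and last $\rho$ edges. Every selected label exceeds $\bar t$, and an edge selected $j$ times has $J_e\ge j$. This proves the claim.

The Dirichlet principle, applied to $\min(1,\operatorname{dist}_\ell(u,\cdot))$, now gives $R(u,v)^{-1}\le\sum_ew_e\ell_e^2$ on $\mathcal A_r^c$.

For $t=1+\delta>\bar t$, path counting, BK and Lemma 1(ii) give
$$\frac1n\sum_e\mathbb P(J_e\ge j\mid x_e=t)\lesssim rt^{2r}(\delta+1/j)\delta,\qquad\frac1n\sum_e\mathbb E[I_e\mid x_e=t]\lesssim\frac{r^2t^{4r}}n .$$
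Multiply the first bound by $(2j-1)/r^2$ and sum over $j\le r$. Using $\delta\ge1/r$ and $r^3\le n$, we obtain
$$\frac1n\sum_e\mathbb E[\ell_e^2\mid x_e=t]\lesssim r\delta^2t^{2r}+\frac{t^{4r}}r\lesssim\frac{e^{4r\delta}}r .$$
Since $4r\le1/(2\varepsilon)$,
$$\mathbb E\sum_ew_e\ell_e^2\lesssim\frac1r\int_{\bar t}^\infty w(t)e^{4r(t-1)}\,dt\lesssim\frac{\varepsilon\, w(\bar t)}r .$$
Thus (5) is $\lesssim r^{-2}$. ∎

## 5. A set on which the field is nearly constant

Let $\mathcal F$ be generated by $\mathcal F_0$ and $T\cap H$. Call the components of $T\cap H$ *blobs*. Put
$$r_0=\lfloor\varepsilon^{-1}N^{-2}\rfloor,\qquad d_u=\sum_{v=1}^n\kappa(s_{uv}).$$
A blob is *tall* if its diameter is at least $2r_0$. Fix $\eta\in(0,1/2)$. From now on, implicit constants may depend on $\eta$.

**Lemma 6.** For large $n$ there is an event $\mathcal E\in\mathcal F$, of probability at least $1-\eta$, on which (4) and the following hold.

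(i) For all $u$ and $k\ge0$, $\#\{v:s_{uv}\le e^k\}\lesssim(1+k)^2\varepsilon n$. Also $\max_ud_u\lesssim\kappa_0\varepsilon n$ and $\sum_ud_u\lesssim\kappa_0(\varepsilon n)^2$.

(ii) Summing over blobs, $\sum_K|K|^2\lesssim n/\varepsilon$ and $\sum_K|K|(\operatorname{diam}K)^2\lesssim n/\varepsilon$.

(iii) There are an $\mathcal F$-measurable vertex set $B$ and point $\zeta\in\mathbb C$ such that $|\phi_u-\zeta|\lesssim1$ on $B$. The set $B$ meets $\asymp N$ blobs. These are tall, lie in distinct components of $H$, and satisfy $|K|\asymp|K\cap B|\asymp\varepsilon^{-2}$. In particular, $m:=|B|\asymp\varepsilon n$.

Moreover, for an absolute constant $A$, outside a subset of $\mathcal E$ of probability $o(1)$,
$$B\subseteq T^*,\qquad|B\cap\mathcal C(1+A\varepsilon)|\gtrsim\varepsilon n. \tag{6}$$

*Proof.* We show that finitely many $\mathcal F$-measurable quantities are bounded in probability, and define $\mathcal E$ by bounding each of them.

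(i) Let $P_k$ count the ordered pairs with $s_{uv}\le4e^k$. By Lemma 5,
$$\sum_{k\ge0}(1+k)^{-4}P_k=O_P((\varepsilon n)^2).$$
Also $\#\{v:s_{uv}\le e^k\}\le\sqrt{P_k}$. Together with (4), these give (i).

(ii) The $H$-component of a vertex has mean size at most $1/\varepsilon$. By Lemma 1(i), the squared length of its longest arm in $H$ has mean $O(1/\varepsilon)$. The diameter of its blob is at most twice that length.

(iii) *Large trees of $H$.* Let $W_1,\dots,W_{N'}$ be the tree components of $H$ with size in $[\varepsilon^{-2},2\varepsilon^{-2}]$. With $p=(1-\varepsilon)/n$, the expected number of size $k$ in this range is
$$\binom nkk^{k-2}p^{k-1}(1-p)^{k(n-k)+\binom k2-k+1}\asymp nk^{-5/2}.$$
Thus $\mathbb EN'\asymp N$. The inequality $\binom{n-k}l/\binom nl\le(1-k/n)^l\le(1-p)^{kl}$ gives $\operatorname{Var}N'\le\mathbb EN'$. So $N'\asymp N$ whp.

Condition on the vertex sets of the $W_i$, and let $v_i$ be the least vertex of $W_i$. Each $W_i$ is a uniform tree, so two given vertices of it are at mean distance $O(1/\varepsilon)$. Each of its edges has mean resistance at most $\min(1,2\tau)\lesssim\varepsilon$. Writing $R_H$ for resistance in $H$, we get
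$$\mathbb Es_{uv_i}\le\mathbb ER_H(u,v_i)\lesssim1\qquad(u\in W_i). \tag{7}$$

*Sprinkling.* Form a graph $\Gamma$ on $\{1,\dots,N'\}$ by joining $i$ and $j$ when an edge of $G_{1+A\varepsilon}$ joins $W_i$ to $W_j$. The edges of $\Gamma$ are independent, with probabilities $\asymp A/N$. For large $A$, Chernoff's bound and a union over at most $4^{N'}$ pairs of sets show that whp
$$\text{any two disjoint sets of size at least }N'/8\text{ are joined by at least }N\text{ edges of }\Gamma. \tag{8}$$
Then $\Gamma$ has a component with more than $7N'/8$ vertices. The union of the corresponding $W_i$ is too large to lie in a small component, so it lies in $\mathcal C(1+A\varepsilon)$.

In the cold case, the same construction at level $t_{j_*}$ has edge probabilities $\gtrsim\Lambda/N$, so it is connected whp. Hence all the $W_i$ lie in $\mathcal C_{j_*}\subseteq T^*$. In the hot case $T^*$ contains every vertex.

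*Locating the field.* The labels between different $W_i$ are independent of the trees and labels inside them. An edge of $G_{1+A\varepsilon}$ has resistance at most $e^{A+1}$. So (7) gives $\sum_{ij\in\Gamma}s_{v_iv_j}=O_P(N)$.

By (8), the $\lceil N'/8\rceil$-th smallest and $\lceil N'/8\rceil$-th largest values of $\operatorname{Re}\phi_{v_i}$ differ by $O_P(1)$. The same holds for the imaginary parts. These four values define an $\mathcal F_0$-measurable rectangle of diameter $O_P(1)$ that contains at least $N'/2$ of the $\phi_{v_i}$. Let $\zeta$ be its centre.

*Few edges of the $W_i$ are missing from $T$.* For an edge $e$ of $W_i$, let $S_e$ be the side of $W_i-e$ not containing $v_i$. The only $H$-edge leaving $S_e$ is $e$. By Lemma 4 and Kirchhoff's formula,
$$\mathbb P(e\notin T\mid\mathcal F_0)\le|S_e|\max_ud_u/w_e .$$
Also $\sum_{e\in W_i}|S_e|/w_e=\sum_{u\in W_i}R_H(u,v_i)$. In the cold case $\kappa_0\lesssim\varepsilon/n$, so $\max d_u=O_P(\varepsilon^2)$. By (7), the total number of missing edges is $O_P(N)$. In the hot case this is trivial.

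*Choice of $B$.* By the preceding bounds and Markov's inequality, for large $C$ the following holds with probability as close to one as we wish. At least $N'/4$ indices $i$ have $\phi_{v_i}$ in the rectangle, $\sum_{u\in W_i}s_{uv_i}\le C\varepsilon^{-2}$, and at most $C$ missing edges.

For each such $i$, take the largest blob in $W_i$. It has at least $\varepsilon^{-2}/(C+1)$ vertices, and at least half of them satisfy $s_{uv_i}\le2C(C+1)$. Put those vertices in $B$. This choice is $\mathcal F$-measurable, and (6) follows from the sprinkling step.

Finally, the expected number of ordered pairs at $H$-distance less than $2r_0$ is at most $2r_0n\le2\varepsilon^{-4}/N$. So whp all the chosen blobs are tall. ∎

For the rest of the paper we work on $\mathcal E$.

## 6. Cutting the tree into small pieces

Given $\mathcal F$, the set $T\setminus H$ is a weighted spanning tree of the network whose vertices are the blobs and whose edges $e\notin H$ have conductances $\kappa(s_e)$. Put
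$$\alpha=\tfrac12\min_{u,v\in B}\kappa(s_{uv})\asymp\kappa_0 .$$
By Lemma 6(iii), an edge joining vertices of $B$ in different blobs is not in $H$. Split each such edge into a *free* edge of conductance $\alpha$ and a parallel *ordinary* edge of conductance $\kappa(s_e)-\alpha$. All other edges of the network are ordinary. Equivalently, each such edge of $T$ is independently declared free with probability $\alpha/\kappa(s_e)$.

Delete the free edges from $T$. This leaves a forest $\Phi$ on the original $n$ vertices, with components $\Phi_1,\dots,\Phi_M$. Each component meets $B$, so $M\lesssim N$. Let $m_i=|\Phi_i\cap B|$, and choose independent uniform roots $z_i\in\Phi_i\cap B$. The *branch* of a vertex is its path in $\Phi$ to its root.

Write $[y]$ for the index of the component containing $y$. We use the weighted Cayley formula: for nonempty $S\subseteq\{1,\dots,M\}$, the number of choices $(y_i)_{i\notin S}$ in $B$ for which the arrows $i\to[y_i]$ always lead to $S$ is
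$$m^{M-|S|-1}\sum_{i\in S}m_i. \tag{9}$$
In particular, $\Phi$ has $m^{M-2}\prod_im_i$ completions to a tree by free edges, and given $\mathcal F$ and $\Phi$ they are equally likely.

The rooted forest therefore has probability proportional to $(\alpha m)^M$ times the product of its ordinary conductances. This is the weighted spanning tree of the ordinary blob network with an extra vertex $\partial$, joined to each vertex of $B$ by conductance $\alpha m$. So we can generate it by Wilson's algorithm rooted at $\partial$.

By Lemma 4, we can also generate the original values $w_e$ on $\Phi\setminus H$. To do so, give each ordinary step of the walk an independent *mark* with law $\kappa(s_e;\cdot)/\kappa(s_e)$.

**Lemma 7.** Whp every branch has length $\lesssim\Lambda^8/\varepsilon$, and the blobs met by any branch starting in $B$ contain $\lesssim\Lambda^8/\varepsilon^2$ vertices in total.

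*Proof.* **Step 1: two counts.** Call $e\in G^*\setminus H$ *$\rho$-inner* if its endpoints have edge-disjoint $\rho$-arms in $G^*-e$. In the cold case, the expected number of such edges is
$$\lesssim n\Lambda\varepsilon\big(\Lambda\varepsilon+1/(\rho+1)\big)^2. \tag{10}$$
In both cases, the expected number of $r_0$-inner edges is thus $O(N^6)$.

A tall blob has at least $r_0+1$ vertices with two disjoint $\lfloor r_0/2\rfloor$-arms in $H$. The expected number of tall blobs is therefore $\lesssim n/(r_0+1)^3\le N^7$, and whp there are at most $N^8$.

Whp every path in $T^*$ of length at least $L$ meets a tall blob. This is trivial if $r_0=0$, which covers the hot case. Otherwise, a path avoiding tall blobs has an edge outside $H$ among any $2r_0$ consecutive edges. It then contains $\gtrsim L/r_0\ge N^2$ edges that are $\lceil1/\varepsilon\rceil$-inner. By (10), the expected number of those is only $O(N\Lambda^3)$.

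**Step 2: the field on the giant component.** Put $g_u=1+|\phi_u-\zeta|^2$. Call an edge $e=uv\notin H$ an *outlet* if
$$w(t^*)\le w_e\le\Lambda^4/\max(g_u,g_v).$$
Fix a grid of $O(N)$ points in $[1+A\varepsilon,t^*]$, containing both endpoints and with mesh at most $\varepsilon$. For $e\in G^*\setminus H$, let $t(e)$ be the first grid point that is at least $x_e$. We claim that whp
$$\text{every }r_0\text{-inner edge }e\text{ lying in }\mathcal C(t(e))\text{ is an outlet.} \tag{11}$$

For a grid point $t$, let $o_t$ be the least vertex of $\mathcal C(t)$. Call $u$ *$t$-bad* if it is within $G_t$-distance $L$ of $o_t$ and $s_{uo_t}>\Lambda^3/w(t)$.

We estimate this under the original law, without restricting to $\mathcal E$. Condition on $G_t$, on the labels outside $G_t$, and on the label of any one specified edge. For the remaining edges $f$ of $G_t$, the variables $w(t)/w_f$ are independent, lie in $[0,1]$, and have mean at most $\min(1,\tau)\lesssim\varepsilon$.

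The sum $Y$ of $w(t)/w_f$ along a fixed geodesic of length at most $L$ thus satisfies $\mathbb Ee^Y\le e^{C\Lambda}$. Since $R(u,o_t)\le Y/w(t)$, the conditional probability that $u$ is $t$-bad is at most
$$\mathbb P(Y>\Lambda^2)+e^{-\Lambda}\le2e^{-\Lambda}.$$

The conditioning determines whether the specified edge is $r_0$-inner. By Step 1, whp no endpoint of an $r_0$-inner edge is bad for any grid point.

Also $\mathbb E|\mathcal C(t)|\lesssim\Lambda\varepsilon n$, by Lemma 1(iii) in the cold case and trivially in the hot case. So the expected number of vertices that are bad for some $t$ is $o(\varepsilon n)$. By (6), whp some vertex of $B\cap\mathcal C(1+A\varepsilon)$ is never bad.

Lemma 2(ii) and the triangle inequality through this vertex and $o_{t(e)}$ now give $g_u\lesssim\Lambda^3/w(t(e))$ for both endpoints $u$ of an edge as in (11). Since $w_e\le e^{A+1}w(t(e))$, claim (11) follows.

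**Step 3: branches contain few outlets.** Condition on $\mathcal F$ and consider the marked walk. By (4), the total conductance of steps from a vertex $u$ whose marks make them outlets is
$$\lesssim\frac{\kappa_0\Lambda^4}{g_u}\sum_ve^{-w(t^*)s_{uv}}\lesssim\frac{\kappa_0\Lambda^6\varepsilon n}{g_u}.$$
In the cold case we used Lemma 6(i) and $w(t^*)\ge e^{-3\Lambda}$. In the hot case the sum is at most $n\lesssim\varepsilon n$.

The $H$-component of $u$ contains only $o(m)$ vertices of $B$, and $1+s_{uv}\lesssim g_u$ for $v\in B$. So the ordinary edges from $u$ to vertices of $B$ in other blobs have total conductance $\gtrsim\kappa_0\varepsilon n/g_u$. From every blob, an outlet step is therefore at most $C\Lambda^6$ times as likely as a step into $B$.

From a blob $K$ meeting $B$, the next step goes to $\partial$ with probability at least
$$\frac{\alpha m|K\cap B|}{\sum_{u\in K}d_u}\gtrsim1 .$$
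Hence, from any blob, the walk reaches $\partial$ after at most one outlet step with probability $\gtrsim\Lambda^{-6}$. By the strong Markov property, it takes more than $\Lambda^7$ outlet steps with probability at most $e^{-c\Lambda}$. A union bound shows that whp every branch starting in a tall blob has at most $\Lambda^7$ outlets.

**Step 4: the pieces between outlets.** Consider a branch starting in a tall blob contained in $T^*$. By (6), it ends in a tall blob in $T^*$, so it lies in $T^*$. Removing any of its edges outside $H$ splits $T^*$ into two trees of diameter at least $2r_0$. All such edges are therefore $r_0$-inner.

Remove the outlets from the branch. A resulting piece either lies in $H$, or its edge $e$ of largest label is outside $H$ and is not an outlet. In the second case, (11) shows that the piece lies in a component of $G_{t(e)}$ other than $\mathcal C(t(e))$. In both cases, Lemma 2(ii) places the piece and all blobs it meets in a small graph. There are at most $\Lambda^7+1$ pieces, which gives both bounds for this branch.

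This covers branches starting in $B$. An arbitrary branch enters $T^*$ within $L$ steps and stays there. By Step 1, it meets a tall blob within $\lceil L\rceil$ further steps. ∎

Put $p_i=m_i/m$ and $\sigma^2=\sum_ip_i^2$. Let $h(v)$ be one plus the length of the branch of $v$, and let $\bar h=m^{-1}\sum_{v\in B}h(v)$.

**Lemma 8.** The variables $N\sigma^2$ and $\varepsilon\bar h$, and their reciprocals, are $O_P(1)$. Whp $\max_ip_i\le N^{-3/5}$.

*Proof.* Put $q_u=d_u/(\alpha m^2)$ and $q(K)=\sum_{u\in K}q_u$. By Lemma 6, $\max q_u\lesssim1/(\varepsilon n)$ and $\sum q_u\lesssim1$.

A walk started at the blob of a uniform vertex of $B$ is an excursion from $\partial$ with its first step removed. Its expected number of visits to $K$ is the total conductance at $K$ divided by that at $\partial$, which is at most $q(K)$.

Run Wilson's algorithm from independent uniform vertices of $B$. Two of them lie in the same component only if their walks meet. Hence
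$$\mathbb E[\sigma^2\mid\mathcal F]\le\sum_Kq(K)^2\lesssim\frac{n/\varepsilon}{(\varepsilon n)^2}=\frac1N .$$
In the other direction, $\sigma^2\ge1/M\gtrsim1/N$.

Let $\mathcal G$ be the event of Lemma 7. If the first two branches satisfy its volume bound, a third walk meets them with probability $\lesssim\Lambda^8\varepsilon^{-2}/(\varepsilon n)=\Lambda^8/N$. Thus
$$\mathbb E\Big[\mathbf 1_{\mathcal G}\sum_ip_i^3\,\Big|\,\mathcal F\Big]\lesssim\Lambda^8N^{-2}=o(N^{-9/5}),$$
which bounds $\max p_i$.

Next, by Cauchy–Schwarz and Lemma 6(ii),
$$\mathbb E[\bar h\mid\mathcal F]\le\sum_Kq(K)(1+\operatorname{diam}K)\lesssim1+\Big(\sum_uq_u^2\Big)^{1/2}(n/\varepsilon)^{1/2}\lesssim1/\varepsilon .$$

For the lower bound, let $X_\rho$ count the ordered pairs at $H$-distance less than $2\rho$, so that $\mathbb EX_\rho\le2\rho n$ for integer $\rho\ge0$. Vertices in one blob with $h\le\rho$ are pairwise at distance less than $2\rho$ in that blob. Since $B$ meets $O(N)$ blobs, Cauchy–Schwarz gives
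$$\#\{v\in B:h(v)\le\rho\}\lesssim\sqrt{NX_\rho}.$$
The right side has mean $\lesssim\sqrt{\varepsilon\rho}\,\varepsilon n$. Taking $\rho=\lfloor\lambda/\varepsilon\rfloor$ and applying Markov's inequality, we get $\mathbb P(\mathcal E,\ \varepsilon\bar h<\lambda/2)\lesssim\sqrt\lambda$ for every $\lambda>0$. ∎

## 7. Gluing the pieces

For a probability vector $p$ on $\{1,\dots,M\}$, the *$p$-tree* $\mathcal P$ is the random rooted tree with law $\prod_ip_i^{\#\text{children of }i}$. Equivalently, it is the weighted spanning tree with conductances $p_ip_j$, with an independent root of law $p$.

Let $\mathcal P_k$ be the subtree spanned by the root and $k$ independent samples from $p$. Camarri and Pitman [6] prove the following two facts.

* The vertex set of $\mathcal P_k$ is distributed as the set of values in an i.i.d. $p$-sequence stopped at its $k$-th repeat.
* If $\max p_i/\sigma\to0$, where $\sigma^2=\sum p_i^2$, then $\sigma\mathcal P_k$ converges in law to the $k$-th tree $\mathcal T_k$ of Aldous's line-breaking construction.

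Also $\mathcal T_k\to\mathcal T$ almost surely in Hausdorff distance [3].

**Lemma 9.** If $\max p_i/\sigma\to0$ and $M\sigma^2=O(1)$, then $\sigma\mathcal P\to\mathcal T$ in law for $d_{GH}$.

*Proof.* For $k\le M$, let $u=k^{1/4}M^{-1/2}$, which is at most $1/4$ for large $M$. The indices with $p_i\ge1/(2M)$ have total mass at least $1/2$. While the values seen in an i.i.d. sequence have mass at most $u$, each draw is a new such index with probability at least $1/4$, and a repeat with probability at most $u$.

The expected number of repeats during this period is thus at most $4u(2uM+1)$. Consequently,
$$\mathbb P\big(p(\mathcal P_k)\le u\big)\le12k^{-1/2}.$$

Given $\mathcal P_k$ with $p(\mathcal P_k)>u$, Wilson's algorithm shows that any given vertex is farther than $\ell_k=\lceil2u^{-1}\log k\rceil$ from $\mathcal P_k$ with probability at most $k^{-2}$. So, except with probability $O(k^{-1/2})$, all of $\mathcal P_{2k}$ is within $\ell_k$ of $\mathcal P_k$. If $k>M/2$, the same holds for all of $\mathcal P$.

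Sum over $k=k_1,2k_1,4k_1,\dots$. With probability $1-O(k_1^{-1/2})$, the Hausdorff distance between $\sigma\mathcal P$ and $\sigma\mathcal P_{k_1}$ is $O(k_1^{-1/5})$. Let $M\to\infty$ and then $k_1\to\infty$. ∎

**Proof of (b).** Given the rooted forest $\Phi$, choose uniformly a pair $(i_0,(y_i)_{i\ne i_0})$, with $y_i\in B$, such that the arrows $i\to[y_i]$ all lead to $i_0$. By (9), there are $m^{M-1}$ choices. Add the edges $z_iy_i$ to $\Phi$, and call the resulting tree $\widetilde T$.

After averaging over the roots, each completion of the unrooted forest has probability
$$\sum_{i_0}m^{1-M}\prod_{i\ne i_0}m_i^{-1}=\Big(m^{M-2}\prod_im_i\Big)^{-1}.$$
So $\widetilde T$ has the same law as $T$ given $\mathcal F$. Given the rooted forest, the arrows form a $p$-tree $\mathcal P$. By Lemma 8, the hypotheses of Lemma 9 hold in probability. Hence $\sigma\mathcal P\to\mathcal T$ in law, and $\mathcal P$ has height $O_P(\sqrt N)$.

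We now compare distances in $\widetilde T$ and $\mathcal P$. Fix $i$, and list the points $y^{(1)},\dots,y^{(k)}$ met by following the arrows from $i$ to $i_0$. By (9), a given admissible list has probability
$$m^{-k}\,p\big(\{i,[y^{(1)}],\dots,[y^{(k)}]\}\big).$$
This is the law of an i.i.d. uniform sequence in $B$, stopped just before it first enters $\Phi_i$ or repeats a component. Here $k$ is the depth of $i$ in $\mathcal P$, and
$$d_{\widetilde T}(z_i,z_{i_0})=\sum_{l\le k}h(y^{(l)}).$$

Let $h_*=\max_vh(v)$. Apply Hoeffding's inequality to the unstopped sequence, with a union bound over $i,k\le M$. Since $M\ge\sigma^{-2}\to\infty$ in probability, whp, for every $i$,
$$\big|d_{\widetilde T}(z_i,z_{i_0})-\bar h\,d_{\mathcal P}(i,i_0)\big|\le h_*\sqrt{2\,d_{\mathcal P}(i,i_0)\log M}.$$

Root $\widetilde T$ at $z_{i_0}$. The last common ancestor of $u$ and $v$ lies in the component indexed by the last common ancestor of $[u]$ and $[v]$ in $\mathcal P$. Every vertex is within $h_*$ of the root of its component. Lemmas 7 and 8 give $h_*/\bar h=O_P(\Lambda^8)$. Therefore
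$$\max_{u,v}\Big|\frac\sigma{\bar h}\,d_{\widetilde T}(u,v)-\sigma\, d_{\mathcal P}([u],[v])\Big|=O_P\big(\Lambda^8N^{-1/4}\sqrt{\log N}\big),$$
which tends to zero. So, conditionally on $\mathcal E$,
$$(\sigma/\bar h)\,\widetilde T\longrightarrow\mathcal T\quad\text{in law.} \tag{12}$$
The diameter of $\mathcal T$ is almost surely positive and finite. Dividing by the diameter and letting $\eta\downarrow0$ proves (b). ∎

**Proof of (a).** Suppose $\beta=o(n^{4/3})$. By Lemma 8, on $\mathcal E$ the scale $\bar h/\sigma$ has order, in probability,
$$\frac{\sqrt N}\varepsilon=\sqrt{\varepsilon n}\asymp\frac n{\sqrt{n+\beta}}\asymp D .$$
Since $\eta$ was arbitrary, (12) shows that $\operatorname{diam}T/D$ and its reciprocal are tight. Section 3 proved the same when $\beta\gtrsim n^{4/3}$.

Every sequence of pairs $(n,\beta)$ has a subsequence of one of these two kinds, or one with $n$ bounded, where tightness is trivial. So the bounds are uniform in $n$ and $\beta$. ∎
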